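# Moduli of logarithmically smooth varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every proper, log smooth, saturated morphism, of any relative dimension, is pulled back from a canonical minimal one. Consequently, polarized log smooth varieties are parametrized by an algebraic stack with a log structure over $\mathbb Z$. Those with ample log canonical bundle form a separated stack with a coarse moduli space. There is no further restriction on the singularities, the boundary or the characteristic.

## 1. Introduction

All log structures are fine and saturated (fs) and live on the étale site. A **family** is a proper, log smooth, saturated morphism $f:X\to S$ from a log algebraic space to a log scheme. Equivalently, $f$ is proper, log smooth and integral, with reduced geometric fibres [Ts, II.4.2]. Its underlying morphism is flat [K1, 4.5], and base change of families commutes with passing to underlying spaces.

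F. Kato [FK] proposed that moduli spaces of log smooth objects, once shown to exist, should supply the degenerations missing from classical moduli spaces; see also [ACG, §4]. Families form a fibred category over *log* schemes. The existence problem is to represent this category by a stack over schemes equipped with a log structure. This is possible exactly when every family is pulled back from a *minimal* one, compatibly with strict base change [G, Sh].

### Previous results

To our knowledge, the problem has been solved only for special classes of varieties.

* F. Kato [FK] solved it for curves.
* Olsson [O2] solved it for families with normal crossings fibres and no horizontal boundary, and applied this to K3 surfaces [O3]. In that case the space of log structures maps to the base by a monomorphism of finite type.
* Degenerations of abelian and toric varieties, equipped with group actions, were treated by Olsson [O4] and Ascher–Molcho [AM].

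For more general singularities, there are descriptions of the log structures on one fixed variety over a log point, with prescribed combinatorial data. These are due to Gross–Siebert [GS1], Corti–Ruddat [CR] and, for products of normal crossings, Engel [E]. The minimal log structures of [GS2] concern maps from curves. Those of Wise [W] concern maps from a *given* family.

### Results

We solve the existence problem for all families. A **model** of a family $X/S$ is a family $X'/S'$ with the same underlying morphism, together with a map $M_{S'}\to M_S$ and an $S$-isomorphism $X\cong X'\times_{S'}S$ that is the identity on underlying spaces. Put
$$\Lambda=\overline M_X^{\rm gp}/f^{-1}\overline M_S^{\rm gp}.$$
For each geometric point $s$ of $S$, we construct a sharp fs monoid $R_s$ and a homomorphism $\beta_s$ with
$$R_s^{\rm gp}=\operatorname{Ext}^1_{X_s}(\Lambda,\mathbb Z)^\vee,\qquad \beta_s:R_s\to\overline M_{S,s}.$$
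We call the family **basic** if every $\beta_s$ is an isomorphism.

**Theorem A.** *Being basic is an open condition on the base and is preserved by strict base change. Every family has a basic model. This basic model is, in a unique compatible way, a model of every other model. Hence the fibred category of families is represented by the stack $\mathcal V$ of basic families, with its tautological log structure.*

**Theorem B.** *Let $Y\to T$ be any proper, flat, finitely presented morphism from an algebraic space to a scheme. The structures of basic family on its base changes are parametrized by an algebraic space that is separated and locally of finite presentation over $T$.*

Write $\omega_{X/S}$ for the determinant of the sheaf $\Omega_{X/S}$ of log differentials.

**Theorem C.**

1. *Families with a relatively ample line bundle are represented by an algebraic stack $\mathcal V^{\rm pol}$ with an fs log structure, locally of finite type over $\mathbb Z$.*
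2. *Families with $\omega_{X/S}$ relatively ample are represented by an algebraic stack $\mathcal V^{\rm can}$ with an fs log structure, locally of finite type over $\mathbb Z$ and with finite diagonal. It has a separated coarse moduli space, and it is Deligne–Mumford in characteristic zero.*

**Corollary D.** *Let $k$ be algebraically closed of characteristic zero. Then $\mathcal V^{\rm pol}_k$ is log smooth over $k$ at every $k$-point $(X,L)$ with $X$ connected, $\omega_X$ trivial and $H^2(X,\mathcal O_X)=0$.*

Section 8 gives an explicit description of $R_s$. It also shows that Theorem A fails if properness is dropped or if "saturated" is weakened to "integral". We make no claim that $\mathcal V^{\rm can}$ is proper, or that it is of finite type after fixing numerical invariants.

### Method

We adapt the idea of Wise [W]. He finds minimal log structures for morphisms by solving a universal extension problem for characteristic sheaves. He moves the solution to the base using a left adjoint $f_!$ to pullback of étale sheaves, and then recovers the log structure as a fibre product.

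Here the unknown is the log structure of $X$ itself. The object to be made universal is therefore the extension
$$0\to f^{-1}\overline M_S^{\rm gp}\to\overline M_X^{\rm gp}\to\Lambda\to0,$$
and the problem lies one cohomological degree higher than Wise's. The main difficulty is to show that the universal extension on one fibre stays universal on nearby fibres. We obtain this from base change for $f_!$, applied both to $X$ and to the closures of its local strata.

## 2. Local structure

### 2.1. Two quoted theorems

Geometric points are spectra of separably closed fields, and $Y_{(y)}$ denotes a strict localization.

**(W)** [W, Theorem 4.5, Corollary 4.5.1]. Let $g:Y\to T$ be flat and locally of finite presentation, with reduced geometric fibres. Then $g^{-1}$ has a left adjoint $g_!$ on étale sheaves, and $g_!$ commutes with base change.

Let $t$ be a geometric point of $T$, with fibre $\iota:Y_t\to Y$. Passing to right adjoints in (W) gives, for every set $B$,
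$$g^{-1}t_*B=\iota_*B.\tag{1}$$
Suppose $T$ is strictly henselian and $y$ lies in the closed fibre. Taking stalks in (1) shows that $Y_{(y)}\times_Tt$ is nonempty and connected.

**(O)** [O1]. For a log scheme $T$, the stack $\mathcal Log_T$ of fs log structures receiving a map from $M_T$ is algebraic and locally of finite presentation over $T$. Its diagonal is of finite presentation. A morphism $X\to T$ is log smooth if and only if $X\to\mathcal Log_T$ is smooth.

**Lemma 2.1.** *Let $X\to T$ be a log morphism whose underlying morphism is proper, flat and finitely presented. The points whose geometric fibres are families form an open subset of $T$, over which $X\to T$ is a family.*

*Proof.* Being saturated is an open condition on $X$ and depends only on the characteristic monoids. Since $X$ is flat over $T$, the fibrewise criterion shows that $X\to\mathcal Log_T$ is smooth at a point if and only if its fibre is. This is also open on $X$. Now use properness. ∎

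By (O) and this lemma, families, models and their morphisms descend along filtered colimits of base rings.

### 2.2. Monoids

Let $f:X\to S$ be log smooth and saturated. Properness is not needed again until Proposition 3.3. Fix a geometric point $x$ over $s$, and put $P=\overline M_{X,x}$ and $Q=\overline M_{S,s}$. Let $C_x$ be the image of $P$ in $\Lambda_x$.

Since $Q\to P$ is local and integral, $Q^{\rm gp}\to P^{\rm gp}$ is injective. Moreover, each $a\in C_x$ has a unique *minimal lift* $\tilde a\in P$, so that
$$P=\coprod_{a\in C_x}(\tilde a+Q).\tag{2}$$
Since $Q\to P$ is saturated, $C_x$ is saturated and $\widetilde{na}=n\tilde a$ for $n\ge0$. For these facts see [K1, 4.1] and [Ts, I.4.1], or [BCW, §2.1]. It follows that $\Lambda_x$ is torsion-free: a torsion element $a$ lies in $C_x$, and $n\tilde a=0$ forces $\tilde a=0$. Put
$$c_x(a,b)=\tilde a+\tilde b-\widetilde{a+b}\in Q .$$

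We say that a face $F$ of $P$ *lies over* $H=F\cap Q$, and we write $\overline F$ for its image in $C_x$. Then $F=\coprod_{a\in\overline F}(\tilde a+H)$, and $F^{\rm gp}/H^{\rm gp}\subset\Lambda_x$.

For a face $H$ of $Q$, let $F(a,H)$ be the face of $P$ generated by $\tilde a$ and $H$. It lies over $H$. Indeed, if $q+p=n\tilde a+h$, then $p=n\tilde a+q'$ by (2), so $q+q'=h$ and $q\in H$. Consequently
$$c_x(a,b)\in H\iff a,b\in\overline F\text{ for some face }F\text{ over }H.\tag{3}$$
For $\Rightarrow$, take $F=F(a+b,H)$. For $\Leftarrow$, note that $c_x(a,b)$ is a summand of $\tilde a+\tilde b\in F$. We also see that $C_x$ is the union of the finitely many $\overline F$ with $F$ over $0$.

### 2.3. Strata

Assume now that $S$ is strictly henselian with closed point $s$. Choose a section $Q\to M_{S,s}$. Since $\Lambda_x$ is free, it extends to a section $P\to M_{X,x}$. These sections are charts. Write $z^p$ for the function given by $p\in P$, and put $\mathbb A_P=\operatorname{Spec}\mathbb Z[P]$.

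On an étale neighbourhood of $x$, the strict morphism
$$X\to S\times_{\mathbb A_Q}\mathbb A_P\tag{4}$$
is smooth. To see this, note that the log differentials of a basis of $\Lambda_x$ are independent in $\Omega_{X/S}\otimes k(x)$, by taking residues. Complete them to a basis using $d\log$ of units. These units lift (4) to a map to $(S\times_{\mathbb A_Q}\mathbb A_P)\times\mathbb G_m^r$, which is étale by [K1, 3.8, 3.12].

For a geometric point $t$ of $S$, let $H_t\subset Q$ be the face of elements vanishing in $\overline M_{S,t}$. Define $F_y\subset P$ in the same way for a geometric point $y$ of $X_{(x)}$. If $y$ lies over $t$, then $F_y$ lies over $H_t$, and $\Lambda_y=\Lambda_x/\overline F_y^{\rm gp}$. For $a\in C_x$, define the open set
$$U_a=\{y:\tilde a\in F_y\}\subset X_{(x)} .$$

**Lemma 2.2.** *Fix $t$, and put $H=H_t$ and $W=X_{(x)}\times_St$. For a face $F$ over $H$, let $W_F\subset W$ be cut out by the $z^p$ with $p\notin F$.*

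(a) *$W_F$ is integral and normal, and $F_y=F$ at its generic point.*

(b) *$U_a\times_St$ is nonempty and connected. For every abelian sheaf $A$ on $S$, we have $\Gamma(U_a,f^{-1}A)=A_s$.*

(c) *$H^1(W,\mathbb Z)=0$.*

*Proof.* (a) The ring $\mathbb Z[F]$ is free over $\mathbb Z[H]$ on the $z^{\tilde a}$ with $a\in\overline F$. Its geometric fibres are graded by the torsion-free group $\Lambda_x$. They have no nonzero homogeneous nilpotents, because $n\tilde a=\widetilde{na}$, so they are reduced.

Let $S_H\subset S$ be cut out by $Q\setminus H$. Near $x$, the closed subspace of $X$ cut out by $P\setminus F$ is smooth over $S_H\times_{\mathbb A_H}\mathbb A_F$. So (W) applies to its projection to $S_H$, and $W_F$ is nonempty and connected.

The fibre $t\times_{\mathbb A_H}\mathbb A_F$ is the normal toric variety of $\overline F$. Thus $W_F$ is a limit, with étale transition maps, of connected affine schemes smooth over this variety. It is therefore integral and normal, and its generic point maps into the torus.

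(b) The scheme $U_a\times_St$ is the union of its intersections with the $W_F$ for which $\tilde a\in F$. Each intersection is irreducible and contains the generic point of $W_{F(a,H)}$. This proves the first assertion.

A section of $f^{-1}A$ on $U_a$ is therefore constant on each geometric fibre. Subtract its value on the closed fibre, which lies in $A_s=\Gamma(S,A)$. The zero set is now open and contains the closed fibre. By flatness it meets every fibre, so it is all of $U_a$.

(c) The finitely many closed subschemes $W_F$ cover $W$. They satisfy $W_F\cap W_{F'}=W_{F\cap F'}$, and they all contain $W_{F(0,H)}$. A $\mathbb Z$-torsor on an integral normal scheme is trivial. So a section of a given torsor over $W_{F(0,H)}$ extends uniquely to each $W_F$. The extensions agree on the intersections, which are connected. Finally, sections of étale sheaves glue along finite closed covers. ∎

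If $x$ is a generic point of its fibre, (b) gives $x\in U_a$ for every $a$, so $\Lambda_x=0$. Thus $f$ is strict, and hence smooth, at the generic points of its fibres.

## 3. Extensions of $\Lambda$

For an abelian sheaf $A$ on $S$, an **$A$-extension** is an exact sequence of étale sheaves
$$0\to f^{-1}A\to E\to\Lambda\to0 .$$

Keep the setting of §2.3, and let $E$ be an $A$-extension on $X_{(x)}$. Any $a\in C_x$ vanishes on $U_a$. By Lemma 2.2(b), it has a *unique* lift $a^E\in E_x$ that vanishes on $U_a$. Put
$$c_x^E(a,b)=a^E+b^E-(a+b)^E\in A_s .$$
These constants are additive under Baer sum, and they are compatible with pushout in $A$ and with strict base change. For $E=\overline M_X^{\rm gp}$, we have $a^E=\tilde a$ and $c^E_x=c_x$. Over a general base, we define them by passing to the strict localization.

**Lemma 3.1.**

(a) *An $A$-extension $E$ on $X_{(x)}$ has no nontrivial automorphisms. It is determined up to isomorphism by $c^E_x$.*

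(b) *For all $t$, $a$ and $b$,*
$$c_x(a,b)\in H_t\ \Longrightarrow\ c^E_x(a,b)\text{ vanishes in }A_t.\tag{$*$}$$

(c) *Let $E_0$ be an $A_s$-extension on the closed fibre of $X_{(x)}$ whose constants satisfy $(*)$. Then $E_0$ extends to an $A$-extension on $X_{(x)}$.*

*Proof.* (a) An automorphism fixes every $a^E$. These sections and $f^{-1}A$ generate $E$, so the automorphism is trivial.

Suppose $c_x^E=0$. Then $a\mapsto a^E$ extends to a homomorphism $\Lambda_x\to E_x$. Its germ at each $y$ kills $\overline F_y$, so it descends to a splitting $\Lambda\to E$. Additivity under Baer sum gives the second assertion.

(b) If $c_x(a,b)\in H_t$, then the generic point of $W_{F(a+b,H_t)}$ lies in $U_a\cap U_b\cap U_{a+b}$. All three lifts vanish there.

(c) Choose a splitting $E_{0,x}=\Lambda_x\oplus A_s$, and write $a^{E_0}=(a,\phi(a))$. Regard $\Lambda_x$ as a constant sheaf. Let $K\subset\Lambda_x\oplus f^{-1}A$ be the subsheaf generated by the sections $(a,\phi(a))$ over the sets $U_a$.

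Let $y$ lie over $t$. By (3) and $(*)$, the map $\phi:\overline F_y\to A_t$ is additive. Hence $K_y$ is the graph of a homomorphism $\overline F_y^{\rm gp}\to A_t$. The quotient by $K$ is therefore an $A$-extension. It has the same constants as $E_0$, so it restricts to $E_0$ by (a). ∎

**Lemma 3.2.** *Let $E$ be an $A$-extension on $X_{(x)}$, and let $y$ be a geometric point of $X_{(x)}$ over $t$.*

(a) *Each $c_y^E(b,b')$ is the image in $A_t$ of a sum of two values of $c^E_x$.*

(b) *If $F_y=F(0,H_t)$, then for all $a,a'\in C_x$ the image of $c_x^E(a,a')$ in $A_t$ is $c_y^E(a_y,a'_y)$.*

*Proof.* Suppose the germ of $\tilde a$ at $y$ is the minimal lift of some $b\in C_y$. Then $U_a$ pulls back to $U_b\subset X_{(y)}$, so the germ of $a^E$ is $b^E$.

(a) Every minimal lift at $y$ arises in this way. Indeed, it is the germ of some $\tilde a+q$, and minimality forces $q\in H_t$. Choose such elements $a,a',a''$ for $b,b',b+b'$.

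There are $v,v'\in\overline F_y$ with $a+a'+v=a''+v'$. The germs of $v^E$ and $v'^E$ at $y$ vanish. So in $A_t$ we have
$$c_y^E(b,b')=c_x^E(a,a')+c^E_x(a+a',v)-c_x^E(a'',v').$$
The germ of $\widetilde{a''}+\widetilde{v'}$ at $y$ is a minimal lift, so $c_x(a'',v')\in H_t$. The last term therefore vanishes by $(*)$.

(b) It suffices to show that the germ of every $\tilde a$ at $y$ is minimal. Suppose $\tilde a+w=p+q+w'$, with $w,w'\in F_y$, $p\in P$ and $q\in Q$. Then $q\in F(a,H_t)\cap Q=H_t$, as required. ∎

Since $A$-extensions have no automorphisms, the presheaf $U\mapsto\operatorname{Ext}^1_U(\Lambda,f^{-1}A)$ is an étale sheaf $\mathcal E(A)$ on $X$. Its stalk at $x$ is the corresponding Ext group on $X_{(x)}$. Indeed, in a chart, $\Lambda$ is pulled back from the finite space of faces of $P$. It thus has a resolution by finite sums of sheaves $\mathbb Z_U$ with $U$ quasi-compact and open, and étale cohomology commutes with the limit defining $X_{(x)}$.

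From now on $f$ is a family.

**Proposition 3.3.** *Let $S$ be strictly henselian with closed point $s$. The restriction map*
$$\operatorname{Ext}^1_X(\Lambda,f^{-1}A)\to\operatorname{Ext}^1_{X_s}(\Lambda,A_s)$$
*is injective. Its image consists of the classes satisfying $(*)$ at every geometric point of $X_s$.*

*Proof.* By Lemma 3.1, $\mathcal E(A)|_{X_s}$ is the subsheaf of $\mathcal E(A_s)$ defined by $(*)$. Proper base change in degree zero gives $\Gamma(X,\mathcal E(A))=\Gamma(X_s,\mathcal E(A)|_{X_s})$. ∎

## 4. The basic monoid

For a geometric point $s$ of $S$, put
$$N_s=\operatorname{Ext}^1_{X_s}(\Lambda,\mathbb Z),\qquad G_s=\operatorname{Hom}(N_s,\mathbb Z).$$
For a geometric point $x$ of $X_s$ and $a,b\in C_x$, let $\gamma_x(a,b)\in G_s$ be the linear form $e\mapsto c^e_x(a,b)$. Let $\Gamma_s\subset G_s$ be the monoid generated by all these forms.

**Lemma 4.1.** *The monoid $\Gamma_s$ is finitely generated, $N_s$ is free of finite rank, and $\Gamma_s^{\rm gp}=G_s$.*

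*Proof.* Fix $x$. The set $C_x\times C_x$ is covered by the finitely many monoids
$$\{(a,b)\in\overline F_1\times\overline F_2:a+b\in\overline F_3\},$$
where the $F_i$ are faces over $0$. Each is finitely generated, being a fibre product of fine monoids. By (3) and $(*)$, the map $a\mapsto a^e$ is additive on each $\overline F_i$. So $\gamma_x$ is additive on each of these monoids, and its values generate a finitely generated monoid.

Stratify $X_s$ by the rank of $\overline M_X$. By Lemma 3.2(b), a point contributes the same forms as any generization in its stratum. The strata have finitely many generic points, so $\Gamma_s$ is finitely generated.

By Lemma 3.1(a) and the sheaf property, the forms have no common kernel. Hence $N_s$ embeds in some $\mathbb Z^n$.

Suppose $\Gamma_s^{\rm gp}\ne G_s$. Then there are a prime $p$ and a class $e\notin pN_s$ whose constants are all divisible by $p$. The induced $\mathbb Z/p$-extension splits, by Lemma 3.1(a). The long exact sequence for Ext then gives $e\in pN_s$, a contradiction. ∎

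**Definition.** The **basic monoid** $R_s$ is the saturation of $\Gamma_s$ in $G_s$.

For a lattice $B$ we have $\operatorname{Ext}^1_{X_s}(\Lambda,B)=\operatorname{Hom}(G_s,B)$. The extension classified by $u$ has constants $u(\gamma_x(a,b))$. In particular, $\overline M_X^{\rm gp}|_{X_s}$ is classified by a map sending $\gamma_x(a,b)$ to $c_x(a,b)$. This map restricts to
$$\beta_s:R_s\to\overline M_{S,s}.$$
By $(*)$ with $t=s$, the equality $c_x(a,b)=0$ implies $\gamma_x(a,b)=0$. Hence $\beta_s^{-1}(0)=0$, and $R_s$ is sharp.

Now let $S$ be strictly henselian with closed point $s$, and choose a chart $Q\to M_S$ as in §2.3. The composite $R_s\to Q\to M_S$ defines a log structure $M^b_S$ with a map to $M_S$. Its characteristic monoid at $t$ is $R_s/J_t$, where $J_t=\beta_s^{-1}(H_t)$. The face $J_t$ is the saturation in $G_s$ of the monoid generated by those $\gamma_x(a,b)$ with $c_x(a,b)\in H_t$.

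Put $\mathcal G=(\overline M^b_S)^{\rm gp}$. By Proposition 3.3, the extension on $X_s$ classified by $\mathrm{id}_{G_s}$ extends uniquely to a $\mathcal G$-extension $E^b$ on $X$. By the same proposition, its pushout to $\overline M_S^{\rm gp}$ is $\overline M_X^{\rm gp}$.

**Proposition 4.2.** *For every geometric point $t$ of $S$, the map $G_t\to\mathcal G_t$ classifying $E^b|_{X_t}$ is an isomorphism. It identifies $R_t$ with $R_s/J_t$, and it identifies $\beta_t$ with the map $R_s/J_t\to Q/H_t$ induced by $\beta_s$.*

*Proof.* Let $\iota:X_t\to X$ be the fibre. By (1), $f^{-1}t_*\mathbb Z=\iota_*\mathbb Z$. Adjunction gives an exact sequence
$$0\to\operatorname{Ext}^1_X(\Lambda,f^{-1}t_*\mathbb Z)\to N_t\to\operatorname{Hom}(\Lambda,R^1\iota_*\mathbb Z).$$
By Lemma 2.2(c), $R^1\iota_*\mathbb Z$ has zero stalks along $X_s$. Every point of $X$ specializes into $X_s$, and the generization maps of $\Lambda$ are surjective. So the last group is zero.

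We compute the first group using Proposition 3.3 with $A=t_*\mathbb Z$. Here $A_s=\mathbb Z$. The map $A_s\to A_{t'}$ is injective if $t'$ lies in the closure of $t$, in which case $H_{t'}\subset H_t$. Otherwise it is zero. So $(*)$ says exactly that the class in $N_s$ annihilates $J_t$.

It follows that pushing out $E^b$ gives a bijection
$$\operatorname{Hom}(\mathcal G_t,\mathbb Z)=\operatorname{Hom}(\mathcal G,t_*\mathbb Z)\longrightarrow N_t .$$
This bijection is the dual of $G_t\to\mathcal G_t$. Both $G_t$ and $\mathcal G_t$ are lattices, so that map is an isomorphism.

The isomorphism sends $\gamma_y$ to $c_y^{E^b}$. Every geometric point $y$ of $X_t$ lifts to $X_{(x)}$ for some $x$ in $X_s$. By Lemma 3.2(a), $\Gamma_t$ therefore lands in the image of $\Gamma_s$. Conversely, for each $x$, Lemma 2.2(a) supplies a point $y$ over $t$ with $F_y=F(0,H_t)$. By Lemma 3.2(b), $\Gamma_t$ is then the whole image of $\Gamma_s$. Saturating gives $R_t=R_s/J_t$.

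The last assertion holds because $E^b$ pushes out to $\overline M_X^{\rm gp}$. ∎

Taking $S$ to be a point shows that $(R_s,\beta_s)$ is unchanged by extension of separably closed fields. So being basic is preserved by strict base change.

**Corollary 4.3.** *For any family, the locus where $\beta_s$ is an isomorphism is open.*

*Proof.* By a limit argument we may assume that $S$ is noetherian. By Proposition 4.2, the locus is stable under generization.

Suppose $t$ specializes to $s$ and $\overline M_S$ has the same rank at both points. Then $H_t=0$ and $J_t=0$, so $\beta_t=\beta_s$. The locus is therefore a union of connected components of rank strata. Being constructible and stable under generization, it is open. ∎

## 5. Proof of Theorem A

A morphism of log structures $M'\to M$ sends nonzero elements of $\overline M'$ to nonzero elements of $\overline M$. It also satisfies
$$M'=\overline M'\times_{\overline M}M.\tag{5}$$
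As in [W], this reduces the construction to characteristic sheaves.

Let $X'/S'$ be a model of $X/S$. It has the same $\Lambda$ and the same $C_x$. By (2), its minimal lifts map to those of $X$, so it has the same sets $U_a$. It therefore has the same monoids $R_s$, and $\beta_s$ is the composite of its map $\beta'_s$ with $\overline M_{S',s}\to\overline M_{S,s}$.

**Proposition 5.1.** *Fix a map of log structures $M_{S'}\to M_S$. Models with this base have no nontrivial automorphisms. The assignment $X'\mapsto\overline M_{X'}^{\rm gp}$ is a bijection from their isomorphism classes to the classes of $\overline M_{S'}^{\rm gp}$-extensions $E$ such that:*

1. *$E$ pushes out to $\overline M_X^{\rm gp}$;*
2. *$c^E_x(a,b)\in\overline M_{S',f(x)}$ for all $x$, $a$ and $b$.*

*Proof.* Write $Q'=\overline M_{S',f(x)}$. Suppose $E$ comes from a model. Then $a^E$ is the minimal lift of $a$ in that model, so both conditions hold. The stalk of $\overline M_{X'}\subset E$ at $x$ is
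$$P'=\coprod_{a\in C_x}(a^E+Q').$$
The map of extensions $E\to\overline M_X^{\rm gp}$ is unique, by Lemma 3.1(a). By (5), $E$ therefore determines the model up to unique isomorphism. This argument also applies étale locally on $X$, so it suffices to prove existence near a point $x$.

Given $E$, define $P'\subset E_x$ by the displayed formula. By condition 2, $P'$ is a monoid, and its group is $E_x$. The map $a\mapsto a^E$ is additive on $\overline F$ for each face $F$ over $0$. Hence $P'$ is finitely generated, and $(na)^E=na^E$.

Since $P'$ is a free $Q'$-set, the map $Q'\to P'$ is integral. Its pushout along a map to a saturated monoid $Q''$ is $\coprod(a^E+Q'')$. This is saturated, because $C_x$ and $Q''$ are saturated and $(na)^E=na^E$. Thus $P'$ is fs and $Q'\to P'$ is saturated. Moreover, $P'\oplus_{Q'}Q=P$, and only $0\in P'$ maps to $0\in P$.

Choose charts for $M_S$ and $M_X$ as in §2.3. By (5), the first induces a compatible chart $Q'\to M_{S'}$. Near $x$, define $M_{X'}$ by the chart $P'\to P\to\mathcal O_X$. We have
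$$S\times_{\mathbb A_{Q'}}\mathbb A_{P'}=S\times_{\mathbb A_Q}\mathbb A_P .$$
By the smoothness of (4) and [K1, 3.5], $X'$ is log smooth and saturated over $S'$, with base change $X$. Its extension has the same constants at $x$ as $E$. By Lemma 3.1(a), the two extensions agree near $x$. ∎

**The universal property.** Let $X^b/S^b$ be a basic model of $X/S$, and let $X'/S'$ be any model. We show that $X^b/S^b$ is a model of $X'/S'$ in exactly one way compatible with $X/S$.

At each $s$, the map $\overline M_{S^b,s}\to\overline M_{S',s}$ must be $\beta'_s\circ(\beta^b_s)^{-1}$. By (5), this determines $M_{S^b}\to M_{S'}$. Proposition 5.1 determines the rest, which proves uniqueness.

By uniqueness and a limit argument, it suffices to prove existence when $S$ is strictly henselian with closed point $s$. The map $\beta'_s\circ(\beta_s^b)^{-1}$ commutes with the maps to $Q$. For both $S^b$ and $S'$, the characteristic monoid at $t$ is the quotient of the one at $s$ by the preimage of $H_t$. So the map extends to characteristic sheaves, and by (5) to a map $M_{S^b}\to M_{S'}$ over $M_S$.

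Now $X^b\times_{S^b}S'$ and $X'$ are two models with base $S'$. On $X_s$, both of their extensions are classified by $\beta'_s$. They are isomorphic by Propositions 3.3 and 5.1.

**Existence.** Basic models are unique up to unique isomorphism, so it suffices to construct them étale locally on $S$.

Over $S_{(s)}$, consider the log structure $M^b_S$ and the extension $E^b$ of §4. Condition 1 of Proposition 5.1 was noted there, and condition 2 follows from Proposition 4.2. We obtain a model that is basic at $s$. It spreads out to an étale neighbourhood of $s$. By Corollary 4.3, it is basic after shrinking that neighbourhood.

**Representability.** A log morphism $S\to\mathcal V$ consists of a basic family on the underlying scheme of $S$, together with a map from its base log structure to $M_S$. Base change gives a functor from these data to families over $S$. It is essentially surjective by existence and fully faithful by the universal property. This proves Theorem A. ∎

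## 6. Proof of Theorem B

We may assume that $T$ is of finite type over $\mathbb Z$. Let $\mathcal V_{Y/T}$ be the stack of basic structures on base changes of $Y/T$.

### 6.1. Algebraicity

We use the following theorem of Hall and Rydh [HR, Theorem 1.2]. Let the source be proper, flat and finitely presented. Let the target be locally of finite presentation and quasi-separated, with affine stabilizers. Then the Hom stack is algebraic, locally of finite presentation and quasi-separated.

Let $\mathcal Z$ be the stack of all enhancements of base changes of $Y/T$ to log morphisms. It maps to the algebraic stack of log structures on $T$-schemes. Its fibre over a log scheme $S$ is $\operatorname{Hom}_S(Y_S,\mathcal Log_S)$.

The stack $\mathcal Log_S$ is quasi-separated by (O). Its stabilizers are affine, since they are subgroups of $\operatorname{Hom}(P^{\rm gp},\mathbb G_m)\rtimes\operatorname{Aut}(P)$ for sharp fs monoids $P$. So $\mathcal Z$ is algebraic, locally of finite presentation and quasi-separated. By Lemma 2.1 and Corollary 4.3, $\mathcal V_{Y/T}$ is an open substack of $\mathcal Z$.

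### 6.2. Automorphisms

Let $X/S$ be a basic family over an algebraically closed field $k$. Let $D$ be $k$ or $k[\epsilon]/(\epsilon^2)$. Let $\psi$ be an automorphism of the log structures of $X_D/S_D$ over the identity of the underlying spaces. We show that $\psi$ is trivial. It follows that all stabilizer group schemes are trivial, so that $\mathcal V_{Y/T}$ is an algebraic space.

First consider the action on characteristic sheaves, for which we may take $D=k$. It permutes the minimal lifts at each $x$. If $\psi(\tilde a)=\tilde b$, then $z^{\tilde a}$ and $z^{\tilde b}$ generate the same ideal of $\mathcal O_{X,x}$.

By flatness of (4), they generate the same ideal in the local ring of $k[P]/(Q\setminus0)$ at the origin. The algebra $k[P]/(Q\setminus0)$ has the monomials $z^{\tilde a}$ as a basis. Comparing coefficients shows that $\tilde a$ and $\tilde b$ divide each other in $P$, so they are equal.

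Thus $\psi$ fixes all minimal lifts, and hence all $c_x(a,b)$. These elements generate $Q^{\rm gp}$, by Lemma 4.1 and basicness. So $\psi$ is trivial on characteristic sheaves.

Therefore $\psi$ is multiplication by a homomorphism $u:\overline M_X^{\rm gp}\to\mathcal O_{X_D}^*$ satisfying
$$u(Q)\subset D^*,\qquad (u(\tilde a)-1)z^{\tilde a}=0 .$$
Since $z^{\tilde a}\neq0$ in $\mathcal O_{X,x}$, we get $u(\tilde a)\equiv1$ modulo $\mathfrak m_x\otimes_kD$. It follows that $u(c_x(a,b))=1$, so $u$ is trivial on $Q$. Then $u$ is trivial on the dense open set where $f$ is strict. Since $X$ is reduced, $u=1$.

### 6.3. Separatedness

Let $V$ be a strictly henselian discrete valuation ring with uniformizer $\pi$ and fraction field $K$. Let $S=\operatorname{Spec}V$, with generic point $\eta$ and closed point $s$. Call a log structure on $S$ **full** if $H_\eta\cong\mathbb N$, with generator mapping to $\pi$ up to a unit.

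**Lemma 6.1.** *Let $M_1$ and $M_2$ be log structures on $S$ that are identified over $\eta$. Then both map to a full log structure, by maps inducing this identification over $\eta$.*

*Proof.* Write the sections of the common generic fibre as $K^*\oplus Q_\eta$. Modulo $V^*$, this is $\mathbb Z\oplus Q_\eta$. Let $Q$ be the saturation of the submonoid generated by $(1,0)$ and the images of the $\Gamma(S,M_i)$.

Then $Q$ is fs and surjects onto $Q_\eta$. It is contained in $\{(n,q):q\ne0\text{ or }n\ge0\}$, so it is sharp. Use the chart $Q\to V$ that sends $(n,0)$ to $\pi^n$ and all other elements to $0$. ∎

We will use the following remark twice. On a flat $V$-space with reduced closed fibre, a section of a line bundle over the generic fibre extends as soon as it is regular at the generic points of the closed fibre. To see this, write it locally as $h/\pi^n$. If $n>0$, then $h$ vanishes on the closed fibre, so $n$ can be lowered.

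**Lemma 6.2.** *Let $X/S$ be a family with $M_S$ full, and let $j:X_\eta\to X$ be the inclusion. Then $M_X^{\rm gp}=j_*M_{X_\eta}^{\rm gp}$. A section of this sheaf lies in $M_X$ if it does so on $X_\eta$ and at the generic points of $X_s$.*

*Proof.* Work at a geometric point $x$ of $X_s$. Put $H=H_\eta$, $F_0=F(0,H)$ and $W=X_{(x)}\times_S\eta$. For a face $F$ over $H$, let $X_F\subset X_{(x)}$ be cut out by $P\setminus F$, and put $W_F=X_F\cap W$. Each $W_F$ is irreducible, by Lemma 2.2(a).

With the chart $F$, the scheme $X_F$ is a strict localization of a log smooth scheme over $(S,H)$. It is therefore log regular. By [K2, 11.6], every unit on $W_F$ is uniquely the product of a unit on $X_F$ and a monomial $z^p$ with $p\in F^{\rm gp}$.

*Surjectivity.* Let $m\in\Gamma(W,M_X^{\rm gp})$. On $W_{F_0}$, the sheaf $\overline M_X^{\rm gp}$ is constant with value $P^{\rm gp}/F_0^{\rm gp}$. After modifying $m$ by an element of $P^{\rm gp}$, we may assume that $\overline m$ vanishes there.

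The zero set of $\overline m$ is open, so it contains the generic point of every $W_F$. It then contains the whole irreducible stratum $\{y:F_y=F\}$, on which $\overline M_X^{\rm gp}$ is constant. Hence $m$ is a unit on $W$.

Write $m|_{W_F}$ as a unit on $X_F$ times $z^{p_F}$. Since $m$ is invertible along $W_{F_0}$, we have $p_F\in F_0^{\rm gp}$. Restricting to $W_{F_0}$ then gives $p_F=p_{F_0}$. After dividing by $z^{p_{F_0}}$, the function $m$ is a unit at every generic point of the closed fibre. By the remark above, it is a unit on $X_{(x)}$.

*Injectivity.* Suppose $(u,p)\in\mathcal O_{X,x}^*\oplus P^{\rm gp}$ is trivial on $W$. Then $p\in F_0^{\rm gp}$ and $uz^p=1$ on $W$. Uniqueness on $X_{F_0}$ gives $p=0$, and flatness gives $u=1$.

*The submonoid.* Suppose $p\in P^{\rm gp}$ lies in $\overline M_X$ on $W$ and at the generic points of the closed fibre. Then $p+w\in P$ for some $w\in F_0$. Enlarging $w$, we may take $w\in H$. So $p=\tilde a+q$ with $a\in C_x$ and $q\in Q^{\rm gp}$. By Lemma 2.2(b), $U_a$ contains a generic point of the closed fibre. Evaluating there gives $q\in Q$. ∎

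We can now check the valuative criterion. Take two basic structures on $Y_V/V$ that agree over $\eta$. By Lemma 6.1, we may pull both back to a common full $M_S$.

At the generic points of the closed fibre, both pullbacks equal $f^*M_S$. By Lemma 6.2, they are therefore the same subsheaf of $j_*M^{\rm gp}_{X_\eta}$. Their maps from $M_S$ and to $\mathcal O_X\subset j_*\mathcal O_{X_\eta}$ also agree.

The two structures are thus basic models of one family, and they are isomorphic by Theorem A. This proves Theorem B. ∎

## 7. Polarized families

**Proof of Theorem C.** The stack $\mathcal Pol$ of proper flat polarized schemes is algebraic and locally of finite type over $\mathbb Z$. Its diagonal is separated and of finite type [St, Tags 0D4X, 0DPS], and its stabilizers are affine. By Theorems A and B, the stack in (1) is represented by a separated relative algebraic space, locally of finite type over $\mathcal Pol$. This proves (1).

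The line bundle $\omega_{X/S}$ is unchanged by passing to a model. So the stack in (2) is represented by $\operatorname{Isom}(L,\omega)$ over $\mathcal V^{\rm pol}$, where $L$ is the universal polarization. Hence $\mathcal V^{\rm can}$ is algebraic and locally of finite type. Its diagonal is separated and of finite type, and its stabilizers are affine.

We check that the diagonal is proper. Let $X_1$ and $X_2$ be objects over a ring $V$ as in §6.3, with their generic fibres identified. Pull both back to a common full $M_S$. We claim that, for every $n\ge0$,
$$\Gamma(X_1,\omega^{\otimes n})=\Gamma(X_2,\omega^{\otimes n})\quad\text{inside }\Gamma(X_\eta,\omega^{\otimes n}).$$

Let $Z$ be the strict localization of $X_2$ at a generic point of its closed fibre. It is the spectrum of a discrete valuation ring with uniformizer $\pi$, and it is strict over $S$. By properness, the map $Z_\eta\to X_1$ extends to a map of schemes $g:Z\to X_1$.

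The module $g^*\Omega_{X_1/S}$ is generated by forms $d\log m$, with $m$ a local section of $M_{X_1}$. On $Z_\eta$, such an $m$ is the product of a unit $u\in\mathcal O_Z^*$, a power of $\pi$, and a section of $M_S^{\rm gp}$. Hence $d\log m=d\log u$, which is regular in $\Omega_{X_2/S}|_Z$.

So every section of $\omega^{\otimes n}$ on $X_1$ is regular at the generic points of the closed fibre of $X_2$. By the remark in §6.3, it is regular on all of $X_2$. Symmetry proves the claim.

Taking Proj of the section rings extends the generic isomorphism to the underlying schemes. By the separatedness in Theorem B, it extends to the basic log structures.

The diagonal is therefore proper with affine fibres, hence finite. The coarse moduli space exists and is separated by [KM]. In characteristic zero the stabilizers are étale, so the stack is Deligne–Mumford. ∎

**Proof of Corollary D.** Let $R$ be the basic monoid of $X$. By (O), we must show that $\mathcal V^{\rm pol}_k\to\mathcal Log_k$ is smooth at $(X,L)$.

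Infinitesimal log smooth deformations of a basic family are basic. So the lifting criterion asks that log smooth deformations of $(X,L)$ over Artinian local $k[[R]]$-algebras be unobstructed. For $X$, this is the log Bogomolov–Tian–Todorov theorem [FP, Theorem 1.1]. That theorem applies to every proper, log smooth, saturated $X$ with trivial $\omega$ over a log point in characteristic zero. The line bundle lifts because $H^2(X,\mathcal O_X)=0$. ∎

## 8. Complements

### Computing $R_s$

The monoids $\overline F$, for faces $F$ over $0$, span a fan in $\Lambda_x\otimes\mathbb R$ with convex support. The proof of Lemma 3.1 identifies $\mathcal E(\mathbb Z)_x$, on the fibre $X_s$, with the integral piecewise linear functions $\phi$ on this fan modulo linear functions. Classes in $N_s$ are thus multivalued piecewise linear functions, as in [GS1].

Such a function is determined by its bends along the interior walls. The only constraint on the bends is balancing around each interior cone of codimension two. All constants $c^e_x$ are nonnegative exactly when $\phi$ is convex, that is, when all bends are nonnegative. The interior walls correspond to the branches at $x$ of the double locus, whose generic points $y$ have $C_y\cong\mathbb Z$. The bend along such a wall is $c_y^e(1,-1)$.

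Consequently, $\operatorname{Hom}(R_s,\mathbb N)$ consists of the weights $\ell_\rho\in\mathbb N$ on the irreducible components $\rho$ of the double locus such that
$$\sum_i\ell_{\rho_i}v_i=0$$
at every point with $C_x\cong\mathbb Z^2$. Here the $v_i$ are the primitive ray generators of the fan at $x$, and $\rho_i$ is the component corresponding to $v_i$.

For curves this gives one free generator per node, as in [FK]. For normal crossings it gives one per connected component of the singular locus, as in [O2]. In general $R_s$ is not free. For example, six planes arranged in a hexagon around a point give six generators, with relations $\ell_1+\ell_2=\ell_4+\ell_5$ and $\ell_2+\ell_3=\ell_5+\ell_6$.

### Saturation is necessary

Let $S$ be the standard log point over an algebraically closed field of characteristic different from $2$. Let $X=\operatorname{Spec}k[x]/(x^2)$, with chart $2:\mathbb N\to\mathbb N$ over $S$. This morphism is proper, log étale and integral. Its fs base change along multiplication by $2$ on $S$ is $S\sqcup S$, which is pulled back from the trivial log point.

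Suppose proper, log smooth, integral morphisms were represented by a stack with a log structure. These three objects would define the same underlying point of that stack, and its log structure would be trivial there. Then $X/S$ would be pulled back from the trivial log point. This is impossible, because $2:\mathbb N\to\mathbb N$ does not split.

### Properness is necessary

Take a constant family of one-nodal log curves over $\mathbb A^1$, and delete the node from the fibre over $0$. A representing log structure would be trivial at $0$, hence trivial near $0$. Nearby fibres would then be log smooth over the trivial log point, and therefore normal. But they are nodal.

## References

[ACG] D. Abramovich, Q. Chen, D. Gillam, Y. Huang, M. Olsson, M. Satriano, S. Sun, *Logarithmic geometry and moduli*, Handbook of Moduli I (2013).

[AM] K. Ascher, S. Molcho, *Logarithmic stable toric varieties and their moduli*, Algebr. Geom. 3 (2016).

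[BCW] L. Battistella, F. Carocci, J. Wise, *Vector bundles on Olsson fans*, arXiv:2602.05685.

[CR] A. Corti, H. Ruddat, *How to make log structures*, arXiv:2312.13867.

[E] P. Engel, *Polync varieties and multiparameter Kulikov models*, arXiv:2601.21871.

[FK] F. Kato, *Log smooth deformation and moduli of log smooth curves*, Internat. J. Math. 11 (2000).

[FP] S. Felten, A. Petracci, *The logarithmic Bogomolov–Tian–Todorov theorem*, Bull. Lond. Math. Soc. 54 (2022).

[G] W. D. Gillam, *Logarithmic stacks and minimality*, Internat. J. Math. 23 (2012).

[GS1] M. Gross, B. Siebert, *Mirror symmetry via logarithmic degeneration data I*, J. Differential Geom. 72 (2006).

[GS2] M. Gross, B. Siebert, *Logarithmic Gromov–Witten invariants*, J. Amer. Math. Soc. 26 (2013).

[HR] J. Hall, D. Rydh, *Coherent Tannaka duality and algebraicity of Hom-stacks*, Algebra Number Theory 13 (2019).

[K1] K. Kato, *Logarithmic structures of Fontaine–Illusie*, in Algebraic Analysis, Geometry, and Number Theory (1989).

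[K2] K. Kato, *Toric singularities*, Amer. J. Math. 116 (1994).

[KM] S. Keel, S. Mori, *Quotients by groupoids*, Ann. of Math. 145 (1997).

[O1] M. Olsson, *Logarithmic geometry and algebraic stacks*, Ann. Sci. École Norm. Sup. 36 (2003).

[O2] M. Olsson, *Universal log structures on semi-stable varieties*, Tohoku Math. J. 55 (2003).

[O3] M. Olsson, *Semistable degenerations and period spaces for polarized K3 surfaces*, Duke Math. J. 125 (2004).

[O4] M. Olsson, *Compactifying Moduli Spaces for Abelian Varieties*, Lecture Notes in Math. 1958 (2008).

[Sh] J. Shentu, *Equivalence of two notions of log moduli stacks*, arXiv:1404.0157.

[St] *The Stacks Project*.

[Ts] T. Tsuji, *Saturated morphisms of logarithmic schemes*, Tunisian J. Math. 1 (2019).

[W] J. Wise, *Moduli of morphisms of logarithmic schemes*, Algebra Number Theory 10 (2016), 695–735.
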